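\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\p}{\mathsf p}
\newcommand{\eps}{\epsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dist}{\operatorname{dist}}

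\begin{document}

\title[Exponential mixing for weakly coupled Lorenz flows]{Exponential mixing for weakly coupled Lorenz flows and other attractors with several neutral directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The statistical theory of singular hyperbolic attractors is largely confined to two-dimensional center-unstable bundles. This leaves out the attractors obtained by coupling several Lorenz systems. They have several nearly neutral directions, are not sectional hyperbolic, and need not satisfy the bunching condition that gives a smooth stable foliation.

We prove that every sufficiently weak $C^2$ coupling of finitely many classical Lorenz attractors has a unique physical measure. It attracts almost every orbit in the trapping region, is exponentially mixing of all orders, satisfies the central limit theorem, and depends H\"older continuously on the coupling. This follows from a general criterion under which all perturbations of a partially hyperbolic attracting set are exponentially mixing. The criterion allows any center-unstable dimension and requires no smoothness of the stable foliation.
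\end{abstract}

\maketitle

\section{Introduction}

The Lorenz vector field
\[
G_0(x,y,z)=\big(10(y-x),\ 28x-y-xz,\ xy-\tfrac83z\big)
\]
has a singular hyperbolic attractor~\cite{Tucker,MPP}: the tangent bundle has a dominated splitting $E^s\oplus E^{cu}$, where $E^s$ is contracted and volume in $E^{cu}$ is expanded. Its physical measure is mixing~\cite{LMP}, and Ara\'ujo and Melbourne~\cite{AM16} proved that the rate is exponential, using the smoothness of the stable foliation~\cite{AM17}. In~\cite{AM19} they dispensed with smoothness. They obtained limit laws for all singular hyperbolic attractors with $\dim E^{cu}=2$, and superpolynomial mixing for an open and dense set of them. The case $\dim E^{cu}>2$ is left open in~\cite{AM19,BM}. Physical measures exist there if area is expanded in every plane of $E^{cu}$, which is called sectional hyperbolicity~\cite{LepY,CYZ}.

The most familiar way to produce a higher-dimensional attractor is to couple low-dimensional ones~\cite{PRK}. Consider
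\begin{equation}\label{eq:net}
\dot X_i=\omega_iG_0(X_i)+F_i(X_1,\dots,X_N),\qquad X_i\in\R^3,\quad i=1,\dots,N,
\end{equation}
with speeds $\omega_i\in[1,2]$ and a small coupling $F=(F_1,\dots,F_N)$. This system has a singular hyperbolic attracting set with $\dim E^{cu}=2N$. For $N\ge2$ it is not sectional hyperbolic, since a product of periodic orbits persists as an invariant $N$-torus tangent to $E^{cu}$. A Poincar\'e section removes only one of the $N$ neutral directions, and the coupling may make the others weakly expanding on some orbits and weakly contracting on others. Because of the equilibrium, there is no uniformly expanded subbundle either. One may therefore ask whether an arbitrarily weak coupling can lock the relative phases of the oscillators and produce several statistical regimes. We show that it cannot.

\subsubsection*{Main results}
Fix $N$ and the speeds, and let $U_0$ be a trapping region for the Lorenz attractor. Theorem~\ref{thm:lorenz} states that for \emph{every} $F$ that is small in the $C^2$ norm, the flow $Z^F_t$ of~\eqref{eq:net} has an invariant probability measure $\mu_F$ whose basin contains Lebesgue almost every point of $U_0^N$. For H\"older observables,
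\[
\Big|\int v\,w\circ Z^F_t\,d\mu_F-\int v\,d\mu_F\int w\,d\mu_F\Big|\le Ce^{-\gamma t}\|v\|_{C^\eta}\|w\|_{C^\eta},
\]
with $C,\gamma>0$ independent of $F$. We also obtain exponential mixing of all orders, exponential convergence of smooth initial distributions, the central limit theorem, and H\"older dependence of $\mu_F$ on $F$.

These conclusions come from Theorem~\ref{thm:main}, which applies to partially hyperbolic attracting sets in any dimension. Its hypotheses concern only the unperturbed flow. Roughly, there should be a unique equilibrium state for the center-unstable Jacobian. This measure should be weakly mixing and bunched on average, and its unstable directions should span $E^{cu}$ after transport along stable leaves. Under natural conditions on the rates, the hypotheses pass to products (Theorem~\ref{thm:product}).

\subsubsection*{Example}
Take $N=2$, $\omega_1=1$ and $\omega_2=2$. The eigenvalues of $DG_0(0)$ are approximately $-22.83$, $-2.67$ and $11.83$. At the equilibrium of~\eqref{eq:net}, the bunching condition for a $C^1$ stable foliation~\cite{AM17} would require $22.83>2(11.83+2.67)$, which is false. So although each factor has a smooth stable foliation, there is no reason for the coupled system to have one, and we cannot pass to a smooth quotient. We use instead that the holonomies are differentiable at points whose future is typical.

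\subsubsection*{Related work}
Tsujii introduced transversality of unstable directions as a mechanism that regularizes densities in a neutral direction~\cite{Ts05}. His condition of virtual expansion~\cite{Ts22} gives quasicompact transfer operators for smooth self-covering maps, and the Cauchy--Schwarz step in Lemma~\ref{lem:cancel} is an adaptation of his argument. DeWitt and Dolgopyat~\cite{DD} study the corresponding condition for conservative random diffeomorphisms. Bortolotti~\cite{Bort} applied transversality to attractors with a Lipschitz stable foliation. The closest result in spirit is due to Tsujii and Zhang~\cite{TZ}. They prove uniqueness of the physical measure for all perturbations of the time-one map of a generic volume-preserving three-dimensional Anosov flow, and exponential mixing for the conservative ones. There the center is one-dimensional and there are no equilibria.

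Our version of virtual expansion is derived from an entropy argument. It combines Misiurewicz's proof of the variational principle with the idea behind Ledrappier's invariance principle~\cite{Led}. Since the quotient dynamics is only known to be H\"older, we do not prove a Lasota--Yorke inequality. A density oscillating at scale $2^{-k}$ is instead followed for a time proportional to $k$, and the part of it with an atypical future is followed for longer. A renewal equation then assembles the scales.

\subsubsection*{Limitations}
The admissible size of the coupling depends on $N$, and neither this size nor the mixing rate is computed. The application to~\eqref{eq:net} relies on Tucker's computer-assisted theorem~\cite{Tucker} for a single Lorenz system.

\subsubsection*{}
Section~\ref{sec:PH} states the general theorem. Section~\ref{sec:hol} treats the stable holonomies, and Section~\ref{sec:count} contains the entropy argument. Small scales are analyzed in Section~\ref{sec:small}, and the general theorem is proved in Section~\ref{sec:stat}. Products and the Lorenz equations are the subject of Section~\ref{sec:lorenz}.

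\subsubsection*{Notation}
The norms $\|\cdot\|_{C^\eta}$ and $\|\cdot\|_{\Lip}$ include the supremum norm. When a map $g$ is understood, $S_n\varphi=\sum_{k<n}\varphi\circ g^k$. We write $A\asymp B$ if $A/B$ is bounded above and below by uniform positive constants.

\section{Partially hyperbolic attracting sets}\label{sec:PH}

Let $G$ be a $C^2$ vector field on $\R^d$ with flow $Z_t$. Let $U$ be a \emph{trapping region}, that is, a bounded open set with $Z_t(\overline U)\subset U$ for $t>0$. Put $\Lambda=\bigcap_{t\ge0}Z_t(\overline U)$. Only a neighborhood of $\overline U$ matters, so all vector fields may be taken to be supported in a fixed ball.

We call $\Lambda$ \emph{partially hyperbolic} if there are a continuous invariant splitting $E^s\oplus E^{cu}$ over $\Lambda$ and constants $C,\omega>0$ such that
\[
\|DZ_t|E^s_x\|\le Ce^{-\omega t},\qquad \|DZ_t|E^s_x\|\,\|DZ_{-t}|E^{cu}_{Z_tx}\|\le Ce^{-\omega t}
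\]
for $x\in\Lambda$ and $t\ge0$. The dimension $q=\dim E^{cu}$ is arbitrary.

Let $W^s_x$ be the strong stable manifold of $x$, tangent to $E^s_x$. For $x,y\in\Lambda$ on the same stable manifold, consider the stable holonomy between small disks tangent to $E^{cu}_x$ and $E^{cu}_y$. Its derivative at $x$, when it exists, is denoted by $H_{xy}:E^{cu}_x\to E^{cu}_y$.

We assume that there is an invariant probability measure $\mu$ on $\Lambda$ with the following properties. Here $E^u_x$ is the sum of its Oseledets spaces with positive exponents.

\begin{itemize}
\item[(H1)] The measure $\mu$ is weakly mixing. Every invariant probability measure $\nu$ on $\Lambda$ satisfies $h_\nu(Z_1)\le\int\log|\det DZ_1|E^{cu}|\,d\nu$, and the inequality is strict if $\nu\ne\mu$.
\item[(H2)] The Lyapunov exponents of $\mu$ on $E^{cu}$ are nonnegative. If $\chi^+$ and $\chi^s$ are the largest exponents on $E^{cu}$ and $E^s$, then $\chi^++\chi^s<0$.
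\item[(H3)] For every Borel set $Y$ with $\mu(Y)=1$, and for $\mu$-a.e.\ $x$, the subspaces $H_{yx}E^u_y$ with $y\in Y\cap W^s_x$ span $E^{cu}_x$.
\end{itemize}
By (H2) and Lemma~\ref{lem:diff} below, the derivatives in (H3) exist for $\mu$-a.e.\ $x$ and all $y\in\Lambda\cap W^s_x$.

\begin{thm}\label{thm:main}
Let $\Lambda$ be a partially hyperbolic attracting set satisfying (H1)--(H3). Then $G$ has a $C^2$ neighborhood in which every vector field $\tilde G$, with flow $\tilde Z_t$, has an invariant probability measure $\tilde\mu$ with the following properties. All constants are uniform in $\tilde G$.
\begin{itemize}
\item[(a)] For Lebesgue almost every $x\in U$ and all continuous $v$, we have $t^{-1}\int_0^tv(\tilde Z_sx)\,ds\to\int v\,d\tilde\mu$.
\item[(b)] For $\eta\in(0,1)$ and $k\ge2$ there are $C,\gamma>0$ such that, for $t_1\le\dots\le t_k$,
\[
\Big|\int\prod_{i=1}^kv_i\circ\tilde Z_{t_i}\,d\tilde\mu-\prod_{i=1}^k\int v_i\,d\tilde\mu\Big|\le Ce^{-\gamma\min_i(t_{i+1}-t_i)}\prod_{i=1}^k\|v_i\|_{C^\eta}.
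\]
\item[(c)] There are $C,\gamma>0$ such that, for every Lipschitz probability density $w$ supported in $U$ and all $t\ge0$,
\[
\Big|\int v\circ\tilde Z_t\;w\,d\Leb-\int v\,d\tilde\mu\Big|\le Ce^{-\gamma t}\|v\|_{\Lip}\|w\|_{\Lip}.
\]
\item[(d)] If $v$ is H\"older and $\int v\,d\tilde\mu=0$, then $t^{-1/2}\int_0^tv\circ\tilde Z_s\,ds$ converges in distribution under $\tilde\mu$ to a centered normal law, possibly degenerate.
\item[(e)] There are $C,\gamma>0$ such that, for $\tilde G_1,\tilde G_2$ in the neighborhood,
\[
\Big|\int v\,d\tilde\mu_1-\int v\,d\tilde\mu_2\Big|\le C\|v\|_{\Lip}\|\tilde G_1-\tilde G_2\|_\infty^\gamma.
\]
\end{itemize}
\end{thm}

The proof occupies the next four sections. We work with $f=Z_T$ for a fixed large $T$, and with $g=\tilde Z_T$ in a $C^2$ neighborhood $\cU$ of $f$, which is shrunk finitely many times. The letters $C,L$ denote large constants and $\alpha$ a small positive one. They may change from line to line and are independent of $g$. Later we introduce small parameters $\eps$ and $\sigma$. The constant $C$ may depend on these, but $L$ and $\alpha$ do not.

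\section{Regularity of the stable holonomies}\label{sec:hol}

This section uses only partial hyperbolicity, ergodicity of $\mu$, and (H2). As explained in~\cite{AM19}, the splitting does not extend invariantly to a neighborhood of $\Lambda$, so the usual statements about holonomies do not apply verbatim. We therefore include proofs.

\subsection{Stable leaves and transverse pairs}
The bundle $E^s$ extends invariantly to a neighborhood of $\Lambda$ and integrates to local stable leaves~\cite[Sections~3 and~4]{AM17}. The construction uses only cone conditions and the Hadamard--Perron theorem. It is therefore uniform in $g$, and the bundle and leaves are continuous in $(x,g)$.

Let $\p_x$ be the orthogonal projection onto $E_x^\perp=(E^s_x)^\perp$. Define
\[
A^n_x=\p_{g^nx}Dg^n(x)|E_x^\perp,\qquad A_x=A^1_x,\qquad J_n(x)=|\det A^n_x|.
\]
Invariance of $E^s$ makes $A^n$ a cocycle. For $g=f$, it is conjugate over $\Lambda$ to $Df^n|E^{cu}$ by $\p$, and we identify the two.

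Fix $\tau>0$ with $|\p v|\ge4\tau|v|$ on $E^{cu}$. For large $T$, the derivative $Df$ maps the cone $\{|\p v|\ge\tau|v|/2\}$ into $\{|\p v|\ge3\tau|v|\}$ over $\Lambda$. By partial hyperbolicity and (H2), for large $T$ there are also positive Lipschitz functions $a,b,\lambda$ such that, on $\Lambda$ and for $g=f$,
\[
\max\{1,\|A\|\}<a,\quad \|A^{-1}\|<b,\quad \|Df|E^s\|<\lambda,\quad \lambda<\tfrac12,\quad b\lambda<\tfrac12,
\]
and $\int\log(ab\lambda)\,d\mu<0$. Fix such a $T$, and fix $\theta>0$ so that
\[
\beta=\log(ab\lambda)+\theta\quad\text{satisfies}\quad\int\beta\,d\mu<0.
\]
Write $a_k(x)=\prod_{j<k}a(g^jx)$, and similarly $b_k$ and $\lambda_k$.

Choose small compact neighborhoods $K\subset\Int K^+$ of $\Lambda$ with $g(K^+)\subset K$ for all $g\in\cU$. Then choose a small $r>0$ such that $K^+$ contains the $100r$-neighborhood of $K$. All points below lie within $50r$ of $K$.

A pair $(x,x')$ is \emph{transverse} if $0<|x'-x|\le20r$ and $|\p_x(x'-x)|\ge\tau|x'-x|$. A \emph{transversal} is a $q$-dimensional $C^1$ disk in which all pairs of distinct points are transverse. If $K^+$, $r$ and $\cU$ are small enough, the following properties hold whenever $|z-x|\le20r$.

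\begin{itemize}
\item[(P1)] We have $\|A_x\|\le a(z)$, $\|A_x^{-1}\|\le b(z)$ and $\|Dg|E^s_x\|\le\lambda(z)$. If $(x,x')$ is transverse, then
\[
b(z)^{-1}\le\frac{|\p_{gx}(gx'-gx)|}{|\p_x(x'-x)|}\le a(z),
\]
and $(gx,gx')$ is transverse provided $|gx'-gx|\le20r$.
\item[(P2)] For $R\le20r$, the local stable leaf $W_R(x)$ consists of those $y$ with $|y-x|\le R$ for which $|g^ky-g^kx|$ is at most $20r$ for all $k\ge0$ and is $o(1/b_k(x))$. It is a graph of small slope over a domain in $E^s_x$, and $|gy-gx|\le\lambda(z)|y-x|$ on it.
\end{itemize}
In particular, a transverse pair never lies on one local leaf. Also $y\in W_R(x)$ and $z\in W_{R'}(y)$ imply $z\in W_{R+R'}(x)$ when $R+R'\le20r$. Finally:
\begin{itemize}
\item[(P3)] If $|g^ky-g^kx|\le20r$ for $0\le k<n$ and $g^ny\in W_{20r}(g^nx)$, then $y\in W_{20r}(x)$.
\end{itemize}

By a \emph{quadrilateral} we mean two transverse pairs $(x,x')$ and $(y,y')$ with $y\in W_{4r}(x)$ and $y'\in W_{4r}(x')$. We abbreviate $x_k=g^kx$.

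\begin{lemma}\label{lem:holder}
\textup{(a)} The map $x\mapsto\p_x$ is uniformly H\"older, and $\|\p_x-\p_y\|\le C|x-y|$ for $y\in W_{20r}(x)$.

\textup{(b)} In a quadrilateral, $|y'-y|\le C|x'-x|^\alpha$.

\textup{(c)} If $y\in W_{20r}(x)$, then $J_k(x)\asymp J_k(y)$. The ratio $J_k(x)/J_k(y)$ converges uniformly to a uniformly H\"older function $\Theta(x,y)$.
\end{lemma}

\begin{proof}
Let $\rho=|x'-x|$ be small. Choose $m\asymp\log(1/\rho)$ with $L^m\rho\le r\lambda_m(x)$, where $L^m$ bounds the $C^2$ norm of $g^m$ on $K^+$. For a unit vector $v\in E^s_x$ we have $|Dg^m(x')v|\le2\lambda_m$. Hence $|\p_{x'}v|\le2b_m\lambda_m\le2^{1-m}$, which proves H\"older continuity. In a quadrilateral, the pairs $(y_k,y_k')$ stay transverse up to time $m$, and $|y'_m-y_m|\le9r\lambda_m$. So $|y'-y|\le Cb_m\lambda_m\le C2^{-m}$, proving (b).

For $y\in W_{20r}(x)$, the vectors $e_k=\p_{y_k}Dg^k(x)v$ satisfy $e_{k+1}=A_{y_k}e_k+O(\lambda_k^2|x-y|)$ and $b_k|e_k|\to0$. Hence $|e_0|\le C\sum_kb_k\lambda_k^2|x-y|$, completing (a).

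By (a), $\log J_1(x_k)-\log J_1(y_k)$ is $O(2^{-k})$, and it has $C^\alpha$ norm at most $CL^k$ as a function of $(x,y)$. Interpolating and summing over $k$ gives (c).
\end{proof}

The next proof follows Pugh and Shub~\cite{PS}. For a transversal $D$, put $j_D(x)=|\det\p_x|T_xD|\asymp1$.

\begin{lemma}\label{lem:ac}
Let $D,D'$ be transversals and let $h:D\to\Int D'$ satisfy $hx\in W_{4r}(x)$. Then $h$ is absolutely continuous, with $\Jac h(x)=\Theta(x,hx)j_D(x)/j_{D'}(hx)$.
\end{lemma}

\begin{proof}
The map $h$ is continuous and injective, and we may assume that $D$ is compact. Since $2\lambda<\min\{1,1/b\}$, property (P1) shows that $g^mD'$ contains a transversal of radius $C^{-1}2^m\lambda_m(x)$ about $g^mhx$. This radius is much larger than $|g^mhx-g^mx|$.

Choose smooth fields of orthogonal projections $\p^m$ converging uniformly to $\p$, with $\|D\p^m\|\le Cm$. For large $m$, define $h_mx\in D'$ by requiring that $g^mh_mx$ lie in the transversal just described and that
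\[
\p^m_{g^mx}(g^mh_mx-g^mx)=0.
\]
By the implicit function theorem, $h_m$ is $C^1$. For $k\le m$ we have $|g^kh_mx-g^khx|\le C\lambda_mb_m/b_k\le C2^{-m}$. Thus $h_m\to h$ and $J_m(h_mx)/J_m(hx)\to1$ uniformly.

Differentiating the defining equation shows that $g^mh_mg^{-m}$ has Jacobian $(1+o(1))j_{g^mD}/j_{g^mD'}$. The Jacobian of $g^m|D$ is $J_mj_D/j_{g^mD}$, and similarly for $D'$. Hence $\Jac h_m$ converges uniformly to the stated expression.

Let $\varphi$ be continuous with compact support in $h(\Int D)$. For large $m$, the map $h_m$ is a local diffeomorphism with the same degree $\pm1$ as $h$ over the support of $\varphi$. So $\int_D\varphi\circ h_m\,\Jac h_m=\int_{D'}\varphi$. Now let $m\to\infty$.
\end{proof}

\subsection{Differentiability at points with a good future}
The failure of bunching along a forward orbit is measured by
\[
\Omega(x)=\sum_{k\ge0}e^{S_k\beta(x)}=\sum_{k\ge0}e^{\theta k}a_k(x)b_k(x)\lambda_k(x)\in[1,\infty].
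\]
Since $\beta$ is Lipschitz, $\Omega(y)\asymp\Omega(x)$ for $y\in W_{20r}(x)$. For $g=f$, the function $\Omega$ is finite $\mu$-almost everywhere.

\begin{lemma}\label{lem:diff}
Suppose that $\Omega(x)<\infty$ and $y\in W_{20r}(x)$. Then $H^{(l)}=(A_y^l)^{-1}\p_{y_l}A^l_x$ converges to a linear map $H_{xy}:E^\perp_x\to E^\perp_y$, and
\begin{equation}\label{eq:Htail}
\|H_{xy}-H^{(l)}\|\le Ce^{-\theta l}\Omega(x),\qquad\|H_{xy}^{\pm1}\|\le C\Omega(x),\qquad|\det H_{xy}|\asymp1.
\end{equation}
Moreover $H_{yz}H_{xy}=H_{xz}$ and $A_yH_{xy}=H_{gx,gy}A_x$. In a quadrilateral,
\begin{equation}\label{eq:diff}
|\p_y(y'-y)-H_{xy}\p_x(x'-x)|\le C\Omega(x)^2|x'-x|^{1+\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:holder}(a), $\p_{y_{l+1}}A_{x_l}-A_{y_l}\p_{y_l}=O(\lambda_l)$ on $E^\perp_{x_l}$. Hence $\|H^{(l+1)}-H^{(l)}\|\le Ca_lb_l\lambda_l$, which gives convergence and the first bound in~\eqref{eq:Htail}. The two identities follow by passing to the limit, using $\p_{z_l}\p_{y_l}-\p_{z_l}=O(\lambda_l)$ for the first. In particular $H_{xy}^{-1}=H_{yx}$. Also $|\det H_{xy}|=\Theta(x,y)$. This proves~\eqref{eq:Htail}.

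For~\eqref{eq:diff} we may assume that $\rho=|x'-x|$ is small. Put
\[
u_k=x_k'-x_k,\qquad v_k=y_k'-y_k,\qquad e_k=\p_{y_k}(v_k-u_k),
\]
so that $|v_k-u_k|\le8r\lambda_k$. Let $m$ be the largest integer with $\rho a_m\le\tau r$. For $k\le m$, both pairs remain transverse, $|u_k|\le\tau^{-1}\rho a_k$, and $|v_k|\le C(|u_k|+|e_k|)$.

Write $u_{k+1}$ and $v_{k+1}$ as integrals of $Dg$ over the segments $[x_k,x_k']$ and $[y_k,y_k']$. These segments are $4r\lambda_k$-close, so
\[
v_{k+1}-u_{k+1}=Dg(y_k)(v_k-u_k)+O\big(r\lambda_k(|u_k|+|v_k|)\big).
\]
Projecting gives
\[
|e_k|\le b(x_k)|e_{k+1}|+Cr\lambda_k(|u_k|+|e_k|).
\]
Here $C$ does not depend on $r$, so we may assume $Cr\lambda_k\le2^{-k-1}$. The last term can then be absorbed at the cost of a convergent product. Since $|e_m|\le8r\lambda_m\le C\rho a_m\lambda_m$, we obtain
\begin{equation}\label{eq:el}
b_l|e_l|\le C\rho\sum_{k=l}^ma_kb_k\lambda_k\le C\rho\,e^{-\theta l}\Omega(x),\qquad0\le l\le m.
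\end{equation}
The case $l=0$ gives $|v_0|\le C\rho\,\Omega(x)$. By Taylor's formula and Lemma~\ref{lem:holder}(a),
\[
e_l=A^l_y\p_yv_0-\p_{y_l}A_x^l\p_xu_0+O\big(L^l\rho^2\Omega(x)^2+\lambda_l|u_l|\big).
\]
Apply $(A^l_y)^{-1}$ and use~\eqref{eq:Htail} and~\eqref{eq:el}. The left side of~\eqref{eq:diff} is then at most $C\Omega(x)^2(\rho e^{-\theta l}+L^l\rho^2)$. Take $l$ to be a small multiple of $\log(1/\rho)$.
\end{proof}

By~\eqref{eq:diff}, $H_{xy}$ is the derivative of the holonomy, so the notation agrees with Section~\ref{sec:PH}. By Fatou's lemma and~\eqref{eq:Htail}, for each $R$,
\begin{equation}\label{eq:cont}
\text{$\{\Omega(x)\le R\}$ is closed in $(x,g)$, and on this set $H_{xy}$ is continuous in $(x,y,g)$.}
\end{equation}

\section{Counting the preimages of a stable leaf}\label{sec:count}

By compactness, we can choose finitely many congruent closed affine $q$-dimensional cubes $D_i$ centered in $K$, and small open balls $V_i$ covering $K$, with the following properties for all $g\in\cU$. The concentric cubes $D_i^+$ of twice the size are transversals of diameter less than $r$. For $x\in\overline V_i$, the leaf $W_r(x)$ meets $\Int D_i$ in a point $\pi_i(x)$. Let $X$ and $X^+$ be the disjoint unions of the $D_i$ and of the $D_i^+$.

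For $x\in X$, $n\ge1$ and $\cA\subset\cP_n(x)$, define
\[
\cP_n(x)=\{y\in X^+:g^ny\in W_{2r}(x)\},\qquad\wt\cA=\sum_{y\in\cA}J_n(y)^{-1}.
\]
By (P3), distinct points of $\cP_n(x)$ in the same cube are $(n,20r)$-separated. In particular $\#\cP_n(x)\le L^n$. If $\Omega(x)<\infty$ and $\xi\in E_x^\perp$ is a unit vector, we pull $\xi$ back as a covector:
\begin{equation}\label{eq:xi}
\xi_y=(H_{g^ny,x}A^n_y)^*\xi\in E^\perp_y.
\end{equation}

\begin{prop}\label{prop:count}
Each of the following holds uniformly in $x\in X$, for all $g$ sufficiently close to $f$ and all $n$ beyond a threshold independent of $g$.
\begin{itemize}
\item[(a)] Given $\eps>0$, we have $\wt\cP_n(x)\le e^{\eps n}$.
\item[(b)] Given a continuous $\varphi$ with $\int\varphi\,d\mu<0$, there is $c>0$ such that $\wt\{y:S_n\varphi(y)\ge-cn\}\le e^{-cn}$.
\item[(c)] There is $c>0$ such that if $\Omega(x)\le e^{cn}$, then $\wt\{y:|\xi_y|\le e^{cn}\}\le e^{-cn}$ for every unit vector $\xi$.
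\end{itemize}
\end{prop}

\begin{proof}
First note that (H1) extends to $f$-invariant measures $\nu$ on $\Lambda$: we have $h_\nu(f)\le\int\log J_1\,d\nu$, with equality only if $\nu=\mu$. Indeed, averaging $\nu$ along the flow changes neither side. If the average is $\mu$, then $\nu=\mu$, because $\mu$ is ergodic for $f$.

If one of the assertions fails, there are sequences $g\to f$, $n\to\infty$, $x\in X$ and $\cA\subset\cP_n(x)$ such that $n^{-1}\log\wt\cA$ tends to a limit $\varpi\ge0$. We suppress the index of the sequences and pass to subsequences freely. We may assume that $\cA$ lies in one cube. In case (a), $\varpi\ge\eps$. In case (b), $S_n\varphi\ge-o(n)$ on $\cA$. In case (c), $\Omega(x)\le e^{o(n)}$, and there are unit vectors $\xi$ with $|\xi_y|\le e^{o(n)}$ on $\cA$.

\vspace{1ex}\noindent\emph{Step 1: an entropy inequality.}
Choose $y\in\cA$ with probability proportional to $J_n(y)^{-1}$. Independently, choose $t$ uniformly in $\{0,\dots,n-1\}$. The law of $p=g^ty$ converges to an $f$-invariant measure $\nu$ on $\Lambda$.

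Let $\cQ$ be the partition of $K^+$ by a cubical grid of diameter less than $r$, so fine that each cell meeting $K$ lies in some $V_i$. Assign one such $i$ to each of these cells. By Fubini's theorem, we can translate the grid so that
\begin{equation}\label{eq:bdry}
\sum_k\nu\{\dist(\cdot,\partial\cQ)<2^{-k/2}\}<\infty.
\end{equation}
Let $Q_k^l$ denote the itinerary from time $k$ to time $l$, and let $\Ent$ denote Shannon entropy. The itinerary $Q_0^{n-1}$ determines $y\in\cA$, so
\[
\Ent(Q_0^{n-1})=\log\wt\cA+\E\log J_n(y)=n\Big(\varpi+\int\log J_1\,d\nu+o(1)\Big).
\]
For fixed $m$, the chain rule and telescoping give
\[
\sum_{t=m}^{n-1}\Ent(Q_{t-m}^{t-1}\mid Q_t^{n-1})=m\Ent(Q_0^{n-1})+O(1).
\]
Fix $l$, and replace the conditioning by $Q_t^{t+l}$ for $t<n-l$. This only increases the terms. By concavity of conditional entropy and $\nu(\partial\cQ)=0$, we get in the limit
\begin{equation}\label{eq:ent}
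m\Big(\varpi+\int\log J_1\,d\nu\Big)\le\Ent_\nu(Q_{-m}^{-1}\mid Q_0^l),
\end{equation}
where the itineraries now refer to the $f$-orbit of $p$. As $l\to\infty$, the right side tends to $mh_\nu(f,\cQ)\le mh_\nu(f)$. So $\varpi=0$ and $\nu=\mu$, and
\begin{equation}\label{eq:eq}
\Ent_\mu(Q_{-m}^{-1}\mid Q_0^\infty)=m\int\log J_1\,d\mu.
\end{equation}
This is already a contradiction in cases (a) and (b). From now on we are in case (c).

\vspace{1ex}\noindent\emph{Step 2: the laws of $\Omega(p)$ are tight.}
Let $\gamma=-\frac13\int\beta\,d\mu$ and $\eps>0$. By the ergodic theorem, there is $k_0$ such that $\varphi=(k_0^{-1}S_{k_0}\beta+2\gamma)^+$ has $\mu$-integral less than $\eps\gamma$ when $g=f$. By the maximal inequality for finite sequences, at most $S_n\varphi(y)/\gamma$ times $t<n$ satisfy $S_k\varphi(g^ty)>\gamma k$ for some $k\le n-t$. Hence, with probability at least $1-2\eps-o(1)$, we have $n-t\ge\eps n$ and
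\[
S_k\beta(p)\le-\gamma k+Ck_0\quad\text{for all }k\le n-t.
\]
On this event,
\[
\Omega(p)=\sum_{k<n-t}e^{S_k\beta(p)}+e^{S_{n-t}\beta(p)}\Omega(g^ny)
\]
is bounded independently of $n$, since $\Omega(g^ny)\asymp\Omega(x)\le e^{o(n)}$.

\vspace{1ex}\noindent\emph{Step 3: the limiting covector annihilates $E^u$.}
We ignore the event $t=0$. Let $\bar p=\pi_i(p)$, where $i$ is assigned to the cell of $p$. Define $\xi_p$ and $\xi_{\bar p}$ as in~\eqref{eq:xi}, with $n-t$ in place of $n$. By Lemma~\ref{lem:diff}, $\xi_{\bar p}=H^*_{\bar pp}\xi_p$.

The joint law of $p$, $\bar p$ and the lines $\R\xi_p$, $\R\xi_{\bar p}$ converges to the law $\hat\mu$ of a quadruple $(p,\bar p,\zeta,\bar\zeta)$. Here $p$ has law $\mu$, and $\bar p$ is the corresponding function of $p$ for the map $f$. By Step~2 and~\eqref{eq:cont}, $\bar\zeta=H^*_{\bar pp}\zeta$ almost surely.

The law of $(p,\zeta)$ is invariant under the projective action of the cocycle $(A^*)^{-1}$. By the Oseledets theorem, $\zeta$ lies almost surely in a single Oseledets space of this cocycle. Write the exponent of that space as $-\chi$. Then $\chi$ is an exponent of $\mu$ on $E^{cu}$, so $\chi\ge0$ by (H2). On the other hand, telescoping gives
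\[
\int\chi\,d\hat\mu=\lim n^{-1}\E\log\big(|\xi_y|/|\xi_{g^ny}|\big)\le0,
\]
because $|\xi_{g^ny}|\ge1/(C\Omega(x))$. So $\chi=0$ and $\zeta\perp E^u_p$ almost surely. Equivalently,
\begin{equation}\label{eq:perp}
\bar\zeta\perp H_{p\bar p}E^u_p\quad\text{almost surely.}
\end{equation}

\vspace{1ex}\noindent\emph{Step 4: the limiting covector is independent of the past.}
Before passing to the limit, fix $t$. If two points of $\cA$ have the same itinerary $Q_t^{n-1}$, then by (P3) their images at time $t$ lie on one local leaf. They therefore have the same $\bar p$, and hence the same $\xi_{\bar p}$. So $(\bar p,\R\xi_{\bar p})$ is a function of $Q_t^{n-1}$.

In the derivation of~\eqref{eq:ent}, we may thus keep in the conditioning any finite partition of the pair $(\bar p,\bar\zeta)$ whose boundaries are $\hat\mu$-null. Refining this partition and letting $l\to\infty$, we get from~\eqref{eq:eq}
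\[
\Ent(Q_{-m}^{-1}\mid Q_0^\infty,\bar p,\bar\zeta)\ge\Ent(Q_{-m}^{-1}\mid Q_0^\infty)\ge\Ent(Q_{-m}^{-1}\mid Q_0^\infty,\bar p)
\]
for every $m$. Hence $Q_{-\infty}^{-1}$ and $\bar\zeta$ are conditionally independent given $\Phi(p)=(Q_0^\infty,\bar p)$.

The pair $(\Phi(p),Q_{-\infty}^{-1})$ determines $p\in\Lambda$. Indeed, if $p'$ has the same data, then (P3) gives $f^{-m}p'\in W_r(f^{-m}p)$ for all $m$, so $|p-p'|\le r2^{-m}$. It follows that $p$ and $\bar\zeta$ are conditionally independent given $\Phi$.

Let $V(\Phi)\subset E^\perp_{\bar p}$ be the range of the conditional expectation, given $\Phi$, of the orthogonal projection onto $H_{p\bar p}E^u_p$. By conditional independence and~\eqref{eq:perp}, $\bar\zeta\perp V(\Phi)$ almost surely. Thus, for $p$ in an $f$-invariant set $Y$ of full measure,
\begin{equation}\label{eq:proper}
H_{p\bar p}E^u_p\subset V(\Phi(p))\ne E^\perp_{\bar p}.
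\end{equation}
By~\eqref{eq:bdry} and the Borel--Cantelli lemma, we may also assume that each $p\in Y$ satisfies $\dist(f^kp,\partial\cQ)\ge2^{-k/2}$ for all large $k$. So finitely many points of $Y$ on one stable manifold have the same value of $\Phi$ after sufficiently many iterates. By~\eqref{eq:proper} and equivariance of $H$, their transported unstable spaces do not span. This contradicts (H3).
\end{proof}

\begin{cor}\label{cor:count}
There are $c,\kappa\in(0,\frac12)$ with the following property. For each $\eps>0$ we can shrink $\cU$ so that, for all $n\ge1$, $x\in X$ and unit vectors $\xi$,
\begin{align}
\sum_{y\in\cP_n(x)}J_n(y)^{-1}&\le Ce^{\eps n},\label{eq:S0}\\
\sum_{y\in\cP_n(x)}J_n(y)^{-1}e^{\kappa S_n\beta(y)}&\le Ce^{-cn},\label{eq:S1}\\
\sum_{y\in\cP_n(x)}J_n(y)^{-1}|\xi_y|^{-\kappa}&\le Ce^{-cn}\quad\text{if }\Omega(x)\le e^{cn}.\label{eq:S2}
\end{align}
\end{cor}

\begin{proof}
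The first bound is Proposition~\ref{prop:count}(a). Let $c_1\in(0,1)$ work in part (b) with $\varphi=\beta$ and in part (c). Both $e^{S_n\beta}$ and $|\xi_y|^{-1}$ are at most $e^{-c_1n}$ outside a set of weight at most $e^{-c_1n}$, and at most $CL^n$ everywhere. So the last two sums are at most
\[
e^{-\kappa c_1n}\wt\cP_n(x)+CL^{\kappa n}e^{-c_1n}.
\]
Take $\kappa$ small, put $c=\kappa c_1/2$, and apply part (a) with $\eps=c$.
\end{proof}

The constants $c$ and $\kappa$ are fixed from now on.

\section{Transfer operators at small scales}\label{sec:small}

\subsection{The operators $P_n$}
Choose smooth functions $\psi_i\ge0$ supported in $V_i$, with $\sum\psi_i=1$ on $K$. We equip $X$ with $q$-dimensional Lebesgue measure. For $u\in L^1(X)$ and $n\ge1$, let $P_nu$ be the density of
\[
\sum_i(\pi_i)_*\big(\psi_i\cdot g^n_*(u\Leb_X)\big),
\]
which exists by Lemma~\ref{lem:ac}. The operators $P_n$ are positive and preserve integrals. They need not form a semigroup. Functions on a cube are extended by zero to its affine span.

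Let $x\in D_i$ and $y\in\cP_n(x)$. The image under $g^n$ of a small neighborhood of $y$ in the span of its cube is a transversal of radius at least $L^{-n}$. By Lemma~\ref{lem:holder}(b), there is a constant $L_0$ such that this transversal meets $W_{3r}(x')$ for all $x'\in D_i^+$ with $|x'-x|\le L_0^{-n}$. Call the intersection point $g^nh_y(x')$. This defines an \emph{inverse branch} $h_y$ with $h_y(x)=y$.

For $L_0$ large, separation shows that distinct $y$ give distinct points $h_y(x')$. Reversing the roles of $x$ and $x'$ shows that every $y'\in X$ with $g^ny'\in W_r(x')$ arises in this way. Hence, for such $x'$ in $D_i$,
\begin{equation}\label{eq:P}
P_nu(x')=\sum_{y\in\cP_n(x)}w_y(x')\,u(h_yx'),\qquad w_y=\psi_i(g^nh_y)\Jac h_y.
\end{equation}
By Lemmas~\ref{lem:holder} and~\ref{lem:ac}, after increasing $L_0$,
\begin{equation}\label{eq:branch}
\Jac h_y\asymp J_n(y)^{-1},\qquad|h_y(x')-y|+J_n(y)|w_y(x')-w_y(x)|\le L^n|x'-x|^\alpha.
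\end{equation}
The Cauchy--Schwarz inequality and~\eqref{eq:S0} give, for Borel sets $B\subset X$,
\begin{equation}\label{eq:L2}
\|P_n(1_Bu)\|_2^2\le\|P_n1_B\|_\infty\|u\|_2^2,\qquad\|P_n1\|_\infty\le Ce^{\eps n}.
\end{equation}

A \emph{cell of level $k$} is obtained by bisecting the sides of some $D_i$ $k$ times. Let $\cV_k$ be the space of functions that are constant on these cells, and let $\E_k$ be the conditional expectation onto $\cV_k$. Put $\Delta_0=\E_0$ and $\Delta_k=\E_k-\E_{k-1}$. For $\sigma>0$, let $\cB_\sigma$ be the Banach space with norm
\[
\|u\|_\sigma=\sum_{k\ge0}2^{\sigma k}\|\Delta_ku\|_2.
\]
It contains the H\"older functions of exponent greater than $\sigma$. On $\cV_k$ we have $\|u\|_\sigma\le C2^{\sigma k}\|u\|_2$ and $\|u\|_\infty\le C2^{qk/2}\|u\|_2$.

\begin{lemma}\label{lem:crude}
There are $\sigma_0>0$ and an integer $M_0\ge1$ such that, for $\sigma\le\sigma_0$, $u\in\cV_k$, $n\ge1$ and $j\ge M_0(n+k)$,
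\begin{align}
\|(1-\E_j)P_nu\|_\sigma&\le C2^{-j/M_0}\|u\|_2,\label{eq:tail}\\
\|P_nu\|_\sigma&\le C2^{\sigma M_0(n+k)}\|P_nu\|_2+C2^{-n-k}\|u\|_2.\label{eq:crude}
\end{align}
\end{lemma}

\begin{proof}
Let $B\subset X^+$ be the $CL^n2^{-\alpha j}$-neighborhood of the boundaries of the cells of level $k$. If $x,x'$ lie in one cell of level $j$, then $u(h_yx')=u(y)$ unless $y\in B$. By~\eqref{eq:P} and~\eqref{eq:branch},
\[
|P_nu(x')-P_nu(x)|\le CL^n\|u\|_\infty\big(2^{-\alpha j}+\#(\cP_n(x)\cap B)\big).
\]
The cardinality is at most $L^n$. A given $y$ belongs to $\cP_n(x)$ for at most one $x$ in each cube. So the integral of the cardinality over $x$ is at most $L^n\Leb(B)\le CL^{n+k}2^{-\alpha j}$. Therefore $\|(1-\E_j)P_nu\|_2\le CL^{n+k}2^{-\alpha j}\|u\|_2$, with a new $\alpha$. For $\sigma_0$ small and $M_0$ large this gives~\eqref{eq:tail}. Splitting $P_nu$ at level $j=M_0(n+k)$ gives~\eqref{eq:crude}.
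\end{proof}

\subsection{Cancellation where the future is good}
Given a large level $k$, put
\[
n=\lfloor\delta k\rfloor,\qquad k'=k-\lfloor cn/2\rfloor,\qquad k''=k-M_1n.
\]
The large integer $M_1$ and the small number $\delta>0$ are chosen in the next proof. Cells of level $k''$ are called \emph{tiles}. A tile is \emph{good} if it contains a point $x$ with $\Omega(x)\le e^{cn}$. Let $\cG$ be the union of the good tiles. The next lemma says that on $\cG$, the operator $P_n$ moves a density to a coarser scale, up to a small error.

\begin{lemma}\label{lem:cancel}
The constants $M_1$ and $\delta$ can be chosen, independently of $\eps$ and $\sigma$, so that for all large $k$ and all $u\in\cV_k$,
\[
\|1_\cG(1-\E_{k'})P_nu\|_2\le Ce^{-cn/4}\|u\|_2.
\]
\end{lemma}

\begin{proof}
Let $\Sigma$ be a good tile, and fix $x\in\Sigma$ with $\Omega(x)\le e^{cn}$. Let $3\Sigma$ be the concentric cube of three times the size. For $y\in\cP_n(x)$, define
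\[
B_y=(\p_y|T_yX^+)^{-1}(A^n_y)^{-1}H_{x,g^ny}\,\p_x|T_xX,\qquad\ell_y(x')=y+B_y(x'-x).
\]
By~\eqref{eq:Htail}, $\|B_y^{\pm1}\|\le L^n$ and $|\det B_y|\asymp J_n(y)^{-1}$. By~\eqref{eq:diff} and Taylor's formula for $g^n$,
\[
|h_y(x')-\ell_y(x')|\le L^n|x'-x|^{1+\alpha}.
\]
Choose $M_1$ so that $\ell_y^{-1}$ maps cells of level $k$ to sets much smaller than a tile. Then choose $\delta$ so small that all branches are defined on $3\Sigma$ and satisfy there
\begin{equation}\label{eq:affine}
|h_y-\ell_y|\le2^{-k}2^{-\alpha k/2},\qquad|w_y-w_y(x)|\le2^{-\alpha k/2}J_n(y)^{-1}.
\end{equation}

Extend the grid of level $k$ to the affine spans of the cubes. Let $\mathcal I_y$ consist of the cells of level $k$ meeting $\ell_y\Sigma$, together with their neighbors. Put
\[
m_y=|\det B_y|^{-1}\sum_{I\in\mathcal I_y}\int_I|u|^2.
\]
We claim that, summing over good tiles,
\begin{equation}\label{eq:mass}
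\sum_\Sigma\sum_yJ_n(y)^{-1}m_y\le C\|u\|_2^2.
\end{equation}
For $I\in\mathcal I_y$, let $\frac12I$ be the concentric cube of half the size. The set $\ell_y^{-1}(\frac12I)$ lies in $3\Sigma$, and by~\eqref{eq:affine} it is mapped into $I$ by $h_y$. Since $u$ is constant on $I$, this gives $m_y\le2^q\int_{3\Sigma}|u\circ h_y|^2$. Hence $J_n(y)^{-1}m_y\le C\int_{h_y(3\Sigma)}|u|^2$.

Each point $y'$ lies in boundedly many of the sets $h_y(3\Sigma)$. Indeed, $y'=h_y(x')$ determines $x'$ in each cube $D_i^+$. The point $x'$ lies in boundedly many $3\Sigma$, and for a given $\Sigma$ the index $y$ is then unique. This proves~\eqref{eq:mass}.

Now replace the branches by their affine approximations:
\[
F_\Sigma=\sum_yw_y(x)F_y,\qquad F_y=u_y\circ\ell_y,\qquad u_y=u1_{\ell_y\Sigma}.
\]
For $x'\in\Sigma$, the points $h_y(x')$ and $\ell_y(x')$ lie in the same cell or in neighboring cells. They lie in the same cell unless $\ell_y(x')$ is within $2^{-k}2^{-\alpha k/2}$ of the grid. Therefore
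\[
\int_\Sigma|u\circ h_y|^2\le Cm_y,\qquad\int_\Sigma|u\circ h_y-F_y|^2\le C2^{-\alpha k/2}m_y.
\]
By the Cauchy--Schwarz inequality, \eqref{eq:affine} and~\eqref{eq:mass}, after decreasing $\delta$,
\begin{equation}\label{eq:err}
\sum_\Sigma\int_\Sigma|P_nu-F_\Sigma|^2\le CL^n2^{-\alpha k/2}\|u\|_2^2\le Ce^{-cn}\|u\|_2^2.
\end{equation}

It remains to estimate $F_\Sigma$. We use the homogeneous Sobolev seminorm of order $\kappa/2$ on $\R^q$,
\[
[F]^2=\int|\zeta|^\kappa|\hat F(\zeta)|^2\,d\zeta\asymp\int\|F(\cdot+t)-F\|_2^2\,|t|^{-q-\kappa}\,dt.
\]
The function $u_y$ is constant on each convex set $I\cap\ell_y\Sigma$, so
\[
\|u_y(\cdot+t)-u_y\|_2^2\le C\min\{1,2^k|t|\}\sum_{I\in\mathcal I_y}\int_I|u|^2.
\]
Integrating in $t$ and changing variables, we obtain
\[
\int|(B_y^*)^{-1}\zeta|^\kappa|\hat F_y(\zeta)|^2\,d\zeta=|\det B_y|^{-1}[u_y]^2\le C2^{\kappa k}m_y.
\]
For $\zeta\ne0$, let $\xi\in E^\perp_x$ be a unit vector with $(\p_x|T_xX)^*\xi$ parallel to $\zeta$. Then $|(B_y^*)^{-1}\zeta|\asymp|\zeta||\xi_y|$. By the Cauchy--Schwarz inequality and~\eqref{eq:S2},
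\begin{align*}
|\zeta|^\kappa|\hat F_\Sigma(\zeta)|^2&\le C\Big(\sum_yJ_n(y)^{-1}|\xi_y|^{-\kappa}\Big)\sum_yJ_n(y)^{-1}|(B_y^*)^{-1}\zeta|^\kappa|\hat F_y(\zeta)|^2\\
&\le Ce^{-cn}\sum_yJ_n(y)^{-1}|(B_y^*)^{-1}\zeta|^\kappa|\hat F_y(\zeta)|^2.
\end{align*}
Together with~\eqref{eq:mass}, this yields $\sum_\Sigma[F_\Sigma]^2\le Ce^{-cn}2^{\kappa k}\|u\|_2^2$. The second expression for the seminorm shows that $\|(1-\E_{k'})F\|_2^2\le C2^{-\kappa k'}[F]^2$. Since $2^{\kappa(k-k')}\le e^{cn/2}$, the lemma follows from~\eqref{eq:err}.
\end{proof}

\subsection{Decay where the future is bad}
A density supported outside $\cG$ is about to follow atypical orbits. These have small total weight, so its $L^2$ norm decreases if we wait long enough. Put $j=M_0(n+k)\le2M_0k$.

\begin{lemma}\label{lem:bad}
There is an integer $M_2\ge2$, independent of $\eps$ and $\sigma$, such that with $m=M_2k$,
\[
\|P_mw\|_2\le Ce^{\eps m-c\kappa n/2}\|w\|_2\quad\text{for all $w\in\cV_j$ vanishing on $\cG$.}
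\]
\end{lemma}

\begin{proof}
We first show that, for any $m\ge1$,
\begin{equation}\label{eq:split}
\|P_m(e^{\kappa S_l\beta})\|_\infty\le Ce^{-cl+\eps(m-l)},\qquad0\le l\le m.
\end{equation}
The cases $l=0$ and $l=m$ are~\eqref{eq:S0} and~\eqref{eq:S1}. Otherwise, suppose that $g^my\in W_r(x)$, and let $z=\pi_i(g^ly)$ for some admissible $i$. Then $z\in\cP_{m-l}(x)$, $y\in\cP_l(z)$ and $J_m(y)\asymp J_l(y)J_{m-l}(z)$. Sum over $y$ using~\eqref{eq:S1}, and then over $z$ using~\eqref{eq:S0}.

Let $\Omega_m=\sum_{l<m}e^{S_l\beta}$. The set $X\setminus\cG$ is covered by $B_1=\{\Omega_m>e^{cn}/2\}$ and $B_2=\{\Omega-\Omega_m>1/2\}$. By~\eqref{eq:split} and subadditivity of $t\mapsto t^\kappa$,
\[
\|P_m1_{B_1}\|_\infty\le Ce^{\eps m-c\kappa n},\qquad\Leb(B_2)\le C\sum_{l\ge m}\int_XP_l(e^{\kappa S_l\beta})\le Ce^{-cm}.
\]
For $M_2$ large, $\|1_{B_2}w\|_2\le C2^{qM_0k}e^{-cm/2}\|w\|_2\le Ce^{-k}\|w\|_2$. Now apply~\eqref{eq:L2} to $1_{B_1}w$ and to $1_{B_2\setminus B_1}w$.
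\end{proof}

\begin{prop}\label{prop:step}
For every sufficiently small $\sigma>0$, there are $c_\sigma>0$ and a choice of $\cU$ with the following property. For all large $k$ and all $u\in\cV_k$ with $\int u=0$, we can write $P_nu=u'+u''$, where $u',u''$ depend linearly on $u$, have integral zero, and satisfy
\[
\|u'\|_\sigma+\|P_mu''\|_\sigma\le C2^{(\sigma-c_\sigma)k}\|u\|_2,\qquad\|u''\|_1\le2\|u\|_1.
\]
\end{prop}

\begin{proof}
Assume that $\|u\|_2=1$. Let $w=1_{X\setminus\cG}\E_jP_nu$, let $\bar w$ be its mean value, and set $u''=w-\bar w$. The $L^1$ bound is clear, and
\[
u'=1_\cG\E_{k'}P_nu+\E_j\big(1_\cG(1-\E_{k'})P_nu\big)+(1-\E_j)P_nu+\bar w.
\]
The first term lies in $\cV_{k'}$ and has $L^2$ norm at most $Ce^{\eps n}$. The second is controlled by Lemma~\ref{lem:cancel}, and the third by~\eqref{eq:tail}. Since $P_m$ preserves integrals, $|\bar w|\le C\|P_mw\|_2$. Hence Lemma~\ref{lem:bad} and~\eqref{eq:L2} give $|\bar w|+\|P_mu''\|_2\le Ce^{3\eps m-c\kappa n/2}$. Applying~\eqref{eq:crude} to $u''$, we obtain
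\[
\|u'\|_\sigma+\|P_mu''\|_\sigma\le C\big(2^{\sigma k'}e^{\eps n}+2^{\sigma M_0(m+j)}e^{3\eps m-c\kappa n/2}+1\big).
\]
The numbers $n$, $m$, $j$ and $k-k'$ are all comparable to $k$, with constants independent of $\sigma$ and $\eps$. So the middle term is bounded when $\sigma$ and $\eps$ are small. Given such a $\sigma$, choose $\eps$ so small that the first term is at most $C2^{\sigma k-\sigma cn/4}$.
\end{proof}

\section{Statistical properties of the perturbed flows}\label{sec:stat}

\subsection{A renewal equation}
Let $\cS$ be the space of Borel functions on $K^+$ for which
\[
\|v\|_\cS=\sup|v|+\sup\Big\{\frac{|v(x)-v(y)|}{|x-y|}:x\in K,\ y\in W_r(x),\ y\ne x\Big\}
\]
is finite. This is a Banach algebra, and $\|v\circ g\|_\cS\le\|v\|_\cS$. For integers $t\ge0$, define $\Gamma_t:L^1(X)\to\cS^*$ by
\[
(\Gamma_tu)(v)=\int_Xv\circ g^t\;u.
\]
The maps $\pi_i$ move points along local stable leaves, so
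\begin{equation}\label{eq:restart}
\|\Gamma_tu\|\le\|u\|_1,\qquad\|\Gamma_tu-\Gamma_{t-n}P_nu\|\le2^{n-t}\|u\|_1\quad\text{for }t\ge n.
\end{equation}
Let $\hat\Gamma(z)=\sum_tz^t\Gamma_t$ for $|z|<1$. By~\eqref{eq:restart}, $\hat\Gamma(z)u-z^n\hat\Gamma(z)P_nu$ extends analytically to $|z|<2$. Its norm is at most $Cne^{\gamma n}\|u\|_1$ when $|z|\le e^\gamma$ and $0\le\gamma\le\frac12$.

Fix $\sigma$ and $\cU$ as in Proposition~\ref{prop:step}. Let $\cB^0_\sigma$ be the subspace of $\cB_\sigma$ of functions with integral zero. Write $n_k,m_k$ for the times attached to level $k$, and define on $\cB^0_\sigma$
\[
R_+(z)u=\sum_{k>k_0}\Big(z^{n_k}(\Delta_ku)'+z^{n_k+m_k}P_{m_k}(\Delta_ku)''\Big).
\]
Since $n_k+m_k=O(k)$, we can choose $\gamma>0$ small and $k_0$ large so that $\|R_+(z)\|\le\frac14$ for $|z|\le e^\gamma$. For an integer $n_*\ge1$, put
\[
R(z)=R_+(z)+z^{n_*}P_{n_*}\E_{k_0}.
\]
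Apply the observation following~\eqref{eq:restart} to $\E_{k_0}u$, to each $\Delta_ku$ with $k>k_0$, and to each $(\Delta_ku)''$. The error from level $k$ is at most $Cke^{\gamma(n_k+m_k)}\|\Delta_ku\|_1$, which is at most $C2^{\sigma k}\|\Delta_ku\|_2$ for small $\gamma$. Summing, we obtain
\begin{equation}\label{eq:renewal}
\hat\Gamma(z)\big(1-R(z)\big)=\mathcal E(z)\quad\text{on }\cB^0_\sigma,\qquad|z|<1,
\end{equation}
where $\mathcal E(z):\cB^0_\sigma\to\cS^*$ is analytic and bounded on $|z|<e^\gamma$, uniformly in $g$.

\begin{lemma}\label{lem:unpert}
Let $g=f$. There is $\gamma_1>0$ such that $\|P_tu\|_1=O(e^{-\gamma_1t})$ for each $u\in\bigcup_k\cV_k$ with $\int u=0$.
\end{lemma}

\begin{proof}
Take any admissible $\sigma$, and take $n_*=1$. Then $R(z)$ is a strict contraction plus an operator of finite rank, and $R(0)=0$. By the analytic Fredholm theorem and~\eqref{eq:renewal}, $\hat\Gamma$ extends meromorphically to $|z|<e^\gamma$. Choose $\gamma_1\in(0,\gamma)$ so that it has no pole in $1<|z|\le e^{\gamma_1}$.

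For a bounded Borel function $\varphi$ on $X$, put $\tilde\varphi=\sum_i\psi_i\,\varphi\circ\pi_i$. Then $\|\tilde\varphi\|_\cS\le C\sup|\varphi|$ and $(\Gamma_tu)(\tilde\varphi)=\int\varphi P_tu$ for $t\ge1$. So $\hat u(z)=\sum_{t\ge1}z^tP_tu$ also extends meromorphically, with values in the dual of the bounded Borel functions. This dual contains $L^1(X)$ isometrically. It suffices to exclude poles of $\hat u$ on the unit circle.

Let $|z_0|=1$. Since $\|P_tu\|_1\le\|u\|_1$, a pole at $z_0$ is at most simple, and $\varrho=\lim_{s\uparrow1}(1-s)\hat u(sz_0)$ exists in $L^1$. We must show that $\varrho=0$.

Apply Proposition~\ref{prop:count}(b), the identity $\Leb(B)=\int P_n1_B$, and the Borel--Cantelli lemma. They show that Lebesgue almost every point of $X$ is generic for $\mu$. So any weak limit $\nu$ of
\[
(1-s)\sum_{t\ge1}(sz_0)^tf^t_*(u\Leb_X),\qquad s\uparrow1,
\]
satisfies $|\nu|\le\|u\|_1\mu$. It also satisfies $z_0f_*\nu=\nu$ and has total mass zero. Weak mixing of $\mu$ gives $\nu=0$. If $\varphi$ is continuous then so is $\tilde\varphi$, and hence $\int\varphi\varrho=\int\tilde\varphi\,d\nu=0$. Thus $\varrho=0$.
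\end{proof}

\begin{prop}\label{prop:decay}
There are $\sigma,\gamma,C>0$ and a choice of $\cU$ such that $\|\Gamma_tu\|\le Ce^{-\gamma t}\|u\|_\sigma$ for all $g\in\cU$, $u\in\cB^0_\sigma$ and $t\ge0$. The number $\sigma$ can be taken arbitrarily small.
\end{prop}

\begin{proof}
Take $\sigma$ small with $2^{\sigma M_0}<e^{\gamma_1/4}$, and choose $\cU$, $\gamma$ and $k_0$ as above. Let $u\in\cV_{k_0}$ have integral zero. For $g=f$, the bound~\eqref{eq:L2} holds for every $\eps$. So Lemma~\ref{lem:unpert} and the inequality $\|\cdot\|_2^2\le\|\cdot\|_1\|\cdot\|_\infty$ give $\|P_nu\|_2=O(e^{-\gamma_1n/3})$. By~\eqref{eq:crude}, $\|P_nu\|_\sigma\to0$. Since $\cV_{k_0}$ is finite-dimensional, we can fix $n_*$ with $\|P_{n_*}\E_{k_0}\|\le\frac18$ on $\cB^0_\sigma$ when $g=f$.

As $g\to f$, the maps $\pi_i$ converge uniformly. So the functions $P_{n_*}u$, which are uniformly bounded, converge weakly in $L^2$. By~\eqref{eq:tail}, they converge in $\cB_\sigma$. After shrinking $\cU$, we therefore have $\|P_{n_*}\E_{k_0}\|\le\frac14$ on $\cB_\sigma^0$ for all $g\in\cU$.

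Decrease $\gamma$ so that $e^{\gamma n_*}\le2$. Then $\|R(z)\|\le\frac34$ for $|z|\le e^\gamma$. By~\eqref{eq:renewal}, $\hat\Gamma$ extends to a uniformly bounded analytic function on $|z|<e^\gamma$. Cauchy's estimates complete the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $u_0=1/\Leb(X)$. By~\eqref{eq:restart},
\[
\Gamma_{t+1}u_0-\Gamma_tu_0=\Gamma_t(P_1u_0-u_0)+O(2^{-t}).
\]
So Proposition~\ref{prop:decay} shows that $\Gamma_tu_0$ converges exponentially fast in $\cS^*$. In particular, $g^t_*(u_0\Leb_X)$ converges weakly to a $g$-invariant probability measure $\tilde\mu$. For $u\in\cB_\sigma$ and continuous $v\in\cS$,
\begin{equation}\label{eq:conv}
\Big|\int_Xv\circ g^t\,u-\int_Xu\int v\,d\tilde\mu\Big|\le Ce^{-\gamma t}\|u\|_\sigma\|v\|_\cS.
\end{equation}

Let $w$ be Lipschitz. We apply~\eqref{eq:conv} in two ways to $\int_Xu_0\,(w\circ g^l)(v\circ g^{l+t})$. First use the density $u_0$ and the observable $w\cdot v\circ g^t$ at time $l$. Then use the density $u_0\,w\circ g^l$ and the observable $v$ at time $l+t$. This second density has norm at most $CL^l\|w\|_{\Lip}$, and its integral is $\int w\,d\tilde\mu+O(e^{-\gamma l}\|w\|_{\Lip})$. Taking $l$ to be a small multiple of $t$ and decreasing $\gamma$, we obtain
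\begin{equation}\label{eq:mix}
\Big|\int w\cdot v\circ g^t\,d\tilde\mu-\int w\,d\tilde\mu\int v\,d\tilde\mu\Big|\le Ce^{-\gamma t}\|w\|_{\Lip}\|v\|_\cS.
\end{equation}

\vspace{1ex}\noindent(a)
Let $v$ be Lipschitz with $\int v\,d\tilde\mu=0$. By~\eqref{eq:conv} and~\eqref{eq:mix}, $\int_X(v\circ g^l)(v\circ g^{l+t})=O(e^{-\gamma l}+e^{-\gamma t})$. Hence $\int_X(S_nv)^2=O(n)$. The Borel--Cantelli lemma along the squares shows that almost every point of $X$ is generic for $(g,\tilde\mu)$.

Genericity is constant on stable leaves. Slicing $V_i$ by planes parallel to $D_i$ and applying Lemma~\ref{lem:ac}, we see that Lebesgue almost every point of $K$ is generic. The same holds in $U$, since for $\cU$ small a fixed iterate of $g$ maps $\overline U$ into $K$.

The diffeomorphism $\tilde Z_s$ maps generic points of $\tilde\mu$ to generic points of $\tilde Z_{s*}\tilde\mu$. For small $s$, it maps an open subset of $U$ into $U$. So $\tilde\mu$ is flow invariant. Applying genericity to $\int_0^Tv\circ\tilde Z_s\,ds$ gives (a).

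\vspace{1ex}\noindent(b)
Write a real time $s\ge0$ as a multiple of $T$ plus a remainder. This shows that $\|v\circ\tilde Z_s\|_\cS\le C\|v\|_{\Lip}$ for all $s\ge0$. We may assume $t_1=0$. With $t=\lfloor t_2/T\rfloor$, we then have $\prod_{i\ge2}v_i\circ\tilde Z_{t_i}=v\circ g^t$, where $\|v\|_\cS\le C\prod_{i\ge2}\|v_i\|_{\Lip}$. So~\eqref{eq:mix} and induction on $k$ prove (b) for Lipschitz observables. The H\"older case follows by mollifying at an exponentially small scale.

\vspace{1ex}\noindent(c)
After a fixed number of iterates, we may assume that $w$ is supported in $K$. Slicing as in (a) and using Lemmas~\ref{lem:holder} and~\ref{lem:ac}, we see that $\sum_i(\pi_i)_*(\psi_iw\Leb)$ has a density $u$ on $X$ with $\|u\|_{C^\alpha}\le C\|w\|_{\Lip}$. Replacing $w\Leb$ by $u\Leb_X$ changes the integral of $v\circ g^t$ by $O(2^{-t}\|v\|_{\Lip})$. We may assume $\sigma<\alpha$. Now apply~\eqref{eq:conv} to the observables $v\circ\tilde Z_s$ with $0\le s\le T$.

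\vspace{1ex}\noindent(d)
Bj\"orklund and Gorodnik~\cite{BG} prove the central limit theorem for flows that are exponentially mixing of all orders on an invariant algebra of bounded functions. The norm on the algebra should be submultiplicative, dominate the supremum norm, and grow at most exponentially under the flow. By (b), this applies to the $C^\eta$ functions on the support of $\tilde\mu$.

\vspace{1ex}\noindent(e)
By~\eqref{eq:conv} with $u=u_0$ and Gronwall's inequality, the difference is at most
\[
C\|v\|_{\Lip}\big(e^{-\gamma t}+L^t\|\tilde G_1-\tilde G_2\|_\infty\big)
\]
for every $t\ge0$. Optimizing in $t$ completes the proof. \qed

\section{Products and coupled Lorenz flows}\label{sec:lorenz}

\subsection{Products}
Recall that a measure-preserving transformation has the \emph{K-property} if the remote past of every finite partition is trivial. This holds for the time-one map of a Bernoulli flow.

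\begin{thm}\label{thm:product}
For $i=1,\dots,N$, let $\Lambda_i$ be a partially hyperbolic attracting set for a flow $Z^i_t$. Suppose that it satisfies (H1)--(H3) with a measure $\mu_i$ for which $Z_1^i$ has the K-property. Suppose also that:
\begin{itemize}
\item[(i)] there are $\omega>\omega'\ge0$ such that $\|DZ^i_t|E^s\|\le Ce^{-\omega t}$ and $\|DZ^i_{-t}|E^{cu}\|\le Ce^{\omega't}$ for all $i$ and $t\ge0$;
\item[(ii)] $\max_i\chi_i^++\max_i\chi^s_i<0$.
\end{itemize}
Then $\Lambda_1\times\dots\times\Lambda_N$ is partially hyperbolic and satisfies (H1)--(H3) with $\mu=\mu_1\times\dots\times\mu_N$. Hence the conclusions of Theorem~\ref{thm:main} hold for all $C^2$-small perturbations of the product flow.
\end{thm}

\begin{proof}
Take $E^s=\bigoplus E^s_i$ and $E^{cu}=\bigoplus E^{cu}_i$. Partial hyperbolicity follows from (i), and (H2) from (ii). The measure $\mu$ is weakly mixing.

If $\nu$ is invariant with marginals $\nu_i$, then
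\[
h_\nu(Z_1)\le\sum_ih_{\nu_i}(Z_1^i)\le\int\log|\det DZ_1|E^{cu}|\,d\nu.
\]
Equality forces $\nu_i=\mu_i$ and additivity of the entropy. We recall why this implies $\nu=\mu$, an argument going back to Berg~\cite{Berg}.

Let $\cQ$ be a finite generator for the first factor. Let $\cR$ be the invariant $\sigma$-algebra of the other factors. By Pinsker's formula, additivity of the entropy gives
\[
\Ent(Q_0^0\mid Q_{-\infty}^{-1},\cR)=\Ent(Q_0^0\mid Q_{-\infty}^{-1}).
\]
So for $B\in\cR$, the conditional probability $\nu(B\mid Q_{-\infty}^k)$ does not depend on $k$. Let $k\to\pm\infty$ and use the K-property. This shows that the first factor is independent of the others. Induction on $N$ gives $\nu=\mu$, proving (H1).

For (H3), let $\mu(Y)=1$ and fix $i$. For almost every value of the other coordinates, the corresponding slice of $Y$ has full $\mu_i$-measure. Stable manifolds, holonomies and unstable spaces of the product are products. Apply (H3) in each slice. For almost every $x$, the span in (H3) then contains $E^{cu}_{x_i}$. The set of $x$ with this property is analytic, so Fubini's theorem applies. Since $i$ is arbitrary, (H3) follows.
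\end{proof}

\subsection{The Lorenz attractor}
Let $Z_t$ now be the flow of $G_0$, with attractor $\Lambda$ and trapping region $U_0$. We use the following known facts.
\begin{itemize}
\item[(L1)] The attractor is singular hyperbolic with $\dim E^{cu}=2$ and $G_0\in E^{cu}$. Its only equilibrium is the origin, where the eigenvalues on $E^{cu}$ are $\lambda^s=-\frac83$ and $\lambda^u>|\lambda^s|$~\cite{Tucker,MPP}.
\item[(L2)] There is a Bernoulli SRB measure $\mu$ whose basin has full volume in $U_0$~\cite{APPV,LMP}.
\item[(L3)] The stable foliation of the uncoupled flow is $C^1$ near $\Lambda$~\cite{AM17}.
\item[(L4)] The quotient of the Poincar\'e map along stable leaves is a map $\bar f$ on $[-1,1]\setminus\{0\}$, with $\bar f(0^+)=-1$ and $\bar f(-1)\in(-1,0)$. It is locally eventually onto, so the iterates of any open interval cover $(-1,1)$. See~\cite{Tucker} and~\cite[Section~2]{LMP}.
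\end{itemize}

\begin{lemma}\label{lem:rates}
On $\Lambda$ we have $\|DZ_t|E^s\|\le Ce^{-41t/3}$ and $\|DZ_{-t}|E^{cu}\|\le Ce^{3t}$ for $t\ge0$. The exponents of $\mu$ are $\chi$, $0$ and $-\frac{41}3-\chi$, where $0<\chi\le13$. In particular (H2) holds.
\end{lemma}

\begin{proof}
The divergence is $-\frac{41}3$, and area in $E^{cu}$ is expanded. This gives the first bound. It also shows that every ergodic measure other than the point mass at the origin has exponents of the stated form with $\chi>0$. So for all ergodic measures, the exponents on $E^{cu}$ are at least $-\frac83$. The uniform growth rate of a continuous linear cocycle is the supremum of its top exponents over ergodic measures~\cite{Schr}. This gives the second bound.

To bound $\chi$, put $w=z-28$. Then
\[
\tfrac12\tfrac d{dt}(y^2+w^2)=-(y^2+w^2)-\tfrac53w^2-\tfrac{224}3w\le-(y^2+w^2)+837.
\]
So $y^2+w^2\le30^2$ on $\Lambda$. For a solution $(v_1,v_2,v_3)$ of the variational equation, let $s^2=v_2^2+v_3^2$ with $s\ge0$. Then
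\[
\tfrac12\tfrac d{dt}(3v_1^2+s^2)\le-30v_1^2-s^2+60|v_1|s\le13(3v_1^2+s^2),
\]
since $60^2\le4\cdot69\cdot14$. Hence $\chi\le13$.
\end{proof}

\begin{prop}\label{prop:lorenz}
The Lorenz attractor satisfies (H1) and (H3).
\end{prop}

\begin{proof}
It suffices to check (H1) for ergodic $\nu$. For the point mass at the origin, it reads $0<\lambda^u+\lambda^s$. For other $\nu$, the right side is the unique positive exponent, so the inequality is Ruelle's. If equality holds, then $\nu$ has conditional measures equivalent to arc length on strong unstable curves~\cite{LY}. Its generic points then fill almost all of a surface tangent to $E^{cu}$. By (L3), they have positive volume, and so $\nu=\mu$ by (L2).

We turn to (H3). Given $Y$, we may assume that it is invariant under $Z_1$. The set of $x\in Y$ where spanning holds is then invariant, so it has measure zero or one. If it has measure zero, we remove it from $Y$. Thus it suffices to show that every Borel set $Y$ of full measure contains two points $x,y$ on one stable manifold with $H_{xy}E^u_x\ne E^u_y$. As in~\cite{LMP,AMV}, the equilibrium supplies the required non-integrability.

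By (L2) and Fubini's theorem, there is an open strong unstable curve $\gamma\subset\Lambda$ such that almost every point of the immersed surface $\Delta=\bigcup_{t>0}Z_t\gamma$ lies in $Y$. This surface is tangent to $E^{cu}$. The tangents to the curves $Z_t\gamma$ form a continuous line field $\mathcal L$ on $\Delta$. It is transverse to $G_0$ and agrees with $E^u$ almost everywhere.

A piece of $\gamma$ projects to an open interval in the domain of $\bar f$. By (L4), the iterates of this interval contain $0$ and $\bar f(-1)$. Therefore some point $z_*\in\gamma$ lies in the two-dimensional stable manifold of the origin. Also, some point $p'\in\Delta$ lies on the strong stable manifold of a point $p\ne0$ in the unstable manifold of the origin.

The tangent plane at $z_*$ to the stable manifold of the origin is $E^s\oplus\R G_0$. So $\gamma$ crosses this manifold transversally. By the inclination lemma, there are $z_j\in\gamma$ and $t_j\to\infty$ with $z_j\to z_*$ and $p_j=Z_{t_j}z_j\to p$. These orbit segments spend all but a bounded time in any given neighborhood of the origin.

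Let $v_j$ be a unit tangent to $\gamma$ at $z_j$. By transversality, its images enter a narrow unstable cone near the origin after a bounded time, and they stay there during the passage. So for each $\eps>0$,
\[
|DZ_{t_j}v_j|\ge C^{-1}e^{(\lambda^u-\eps)t_j},\qquad|\det DZ_{t_j}|E^{cu}_{z_j}|\le Ce^{(\lambda^u+\lambda^s+\eps)t_j}.
\]
Taking $2\eps<|\lambda^s|$, we find
\[
\sin\angle\big(\mathcal L(p_j),G_0(p_j)\big)=\frac{|\det DZ_{t_j}|E^{cu}_{z_j}|\;|v_j\wedge G_0(z_j)|}{|DZ_{t_j}v_j|\,|G_0(p_j)|}\longrightarrow0.
\]

The stable manifold of $p_j$ meets the local sheet of $\Delta$ through $p'$ in a point $p_j'\to p'$. At these points the angle between $\mathcal L$ and $G_0$ is bounded below. By (L3), the maps $H_{p_jp_j'}$ and their inverses are uniformly bounded. They preserve the flow direction, since the flow preserves the stable foliation. Hence $H_{p_jp_j'}\mathcal L(p_j)\ne\mathcal L(p_j')$ for large $j$.

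Fix such a $j$. The holonomy is a $C^1$ diffeomorphism between neighborhoods of $p_j$ and $p_j'$ in their sheets, and the two lines remain distinct on small neighborhoods. Almost every pair of corresponding points lies in $Y$ and has $\mathcal L=E^u$. This gives the required pair.
\end{proof}

\begin{thm}\label{thm:lorenz}
Let $N\ge1$ and $\omega_1,\dots,\omega_N\in[1,2]$. Fix a bounded neighborhood $U_1$ of $\overline U_0^{\,N}$. There is $\eps_0>0$ such that, for every coupling with $\|F\|_{C^2(U_1)}\le\eps_0$, the system~\eqref{eq:net} has an invariant probability measure $\mu_F$ satisfying conclusions (a)--(e) of Theorem~\ref{thm:main} with $U=U_0^N$. In particular, $\mu_F$ is the only physical measure whose basin meets $U_0^N$ in positive volume. It is exponentially mixing of all orders, with constants independent of $F$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:rates}, Proposition~\ref{prop:lorenz} and (L2), each vector field $\omega_iG_0$ satisfies (H1)--(H3) and has the K-property. Condition (i) of Theorem~\ref{thm:product} holds with $\omega=\frac{41}3$ and $\omega'=6$. Condition (ii) holds because
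\[
\max_i\chi_i^++\max_i\chi_i^s\le2\chi-\big(\tfrac{41}3+\chi\big)\le13-\tfrac{41}3<0.
\]
The result now follows from Theorem~\ref{thm:product}.
\end{proof}

\end{document}
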